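\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\numberwithin{equation}{section}

\begin{document}

\title{Proper special Lagrangian immersions of open manifolds \\ via twisting at the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

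\begin{abstract}
We prove that a connected manifold $M$ of dimension $n \geq 2$ admits a proper special Lagrangian immersion into $\C^n$ if and only if $M$ is noncompact and orientable and $TM \otimes \C$ is trivial. This follows from a Runge approximation theorem and $h$-principle for proper special Lagrangian immersions. In particular, every open orientable $3$-manifold is a properly immersed associative submanifold of $\R^7$, and every open orientable $4$-manifold is a properly immersed Cayley submanifold of $\R^8$.
\end{abstract}

\tableofcontents

\section{Introduction} \label{introsec}

In this paper we determine which manifolds occur as properly immersed special Lagrangian submanifolds of $\C^n$. An immersion of an $n$-manifold $M$ into $\C^n$ is \emph{special Lagrangian} if it pulls back the K\"ahler form and the imaginary part of the holomorphic volume form to zero. Such an immersion is calibrated in the sense of Harvey--Lawson~\cite{HL}. Three restrictions on $M$ are immediate: it is noncompact, it is orientable, and its complexified tangent bundle is trivial. \emph{We show that for $n \geq 2$ there are no others.}

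Complete examples have mostly come from a special ansatz or from gluing. The conormal bundle of an austere submanifold of $\R^n$ is special Lagrangian~\cite{HL}, and Ionel--Karigiannis--Min-Oo~\cite{IKM} found analogues for the exceptional calibrations. Borisenko~\cite{Bo} and Karigiannis--Leung~\cite{KL} deformed these bundles by ``twisting'' them with special sections. The resulting equations are very restrictive, as the classification of Ivey--Karigiannis~\cite{IK} shows. Many constructions using symmetries or rulings are surveyed by Joyce~\cite{J}. Gluing has produced cones with links of higher genus (Haskins--Kapouleas~\cite{HK}), examples with many ends (Pacini~\cite{Pac}), and examples with boundary and prescribed conical singularities (Dimler--Gaia~\cite{DG}). Bryant~\cite{Br} and Robles--Salur~\cite{RS} do realize prescribed manifolds as calibrated submanifolds, but in an incomplete ambient space built around the given manifold. To our knowledge, neither a characterization of the possible diffeomorphism types in $\C^n$ nor a Runge theorem has appeared for any $n \geq 3$.

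Our main results are Theorems~\ref{rungethm} and~\ref{classthm}. The first says that a special Lagrangian immersion of a compact domain ``without holes'' in an open manifold $M$ can be approximated by \emph{proper} special Lagrangian immersions of all of $M$, provided that its differential and its Liouville class extend topologically. The second is the characterization stated above. It is a calibrated counterpart of the Gromov--Lees theorem on Lagrangian immersions~\cite{Gr, Le}. No finiteness or tameness is assumed, and no points are removed from $M$. For example, the theorem applies to the Whitehead manifold and to every exotic $\R^4$. It also bears on the question, raised at the end of~\cite{KL}, of what else lies near a calibrated subbundle. In the topology of smooth convergence on compact sets, every special Lagrangian twisted conormal bundle is a limit of proper special Lagrangian immersions of the same manifold that are not ruled at all.

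When $n=2$, special Lagrangians are holomorphic curves for another complex structure, and results of this kind belong to classical function theory. There is a parallel theory for minimal surfaces, based on the Weierstrass representation~\cite{AFL}. We borrow two ideas from these subjects. One is the approximate solution of Riemann--Hilbert problems, which makes the boundary of a curve spin rapidly through a family of discs, as in Forstneri\v c--Globevnik~\cite{FG} and Alarc\'on--Forstneri\v c~\cite{AF}. The other is the strategy of Alarc\'on--L\'opez~\cite{AL} for properness: first send a thin part of the boundary far away, and then move each remaining piece while keeping a coordinate function fixed. We also use the holonomic approximation theorem of Eliashberg--Mishachev~\cite{EM}, and the observation of Solomon--Yuval~\cite{SY} that a Lagrangian boundary condition for a special Lagrangian is a Dirichlet condition.

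For $n \geq 3$ there is no representation formula and solutions cannot be added. Our substitute is a nonlinear twisting construction. If part of the boundary of a special Lagrangian is foliated by hypersurfaces, each lying in another special Lagrangian ``sheet'', then we can make the boundary spiral through these sheets, like the ramp of a parking garage. To reach infinity we need large sheets, and these are produced by the same construction. The resulting induction ends with straight lines in $\C$.

Section~\ref{prelimsec} sets up the perturbation theory, and Section~\ref{twistsec} contains the twisting construction. The induction is carried out in Section~\ref{facesec}, and the main theorems are proved in Section~\ref{propersec}. Section~\ref{examplesec} gives examples, including the exceptional cases, and Section~\ref{conclusionsec} lists some remaining questions. A regularity lemma is deferred to the Appendix.

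\section{Families of special Lagrangian immersions} \label{prelimsec}

On $\C^n$, with coordinates $z = x + iy$, we put
\[
\lambda = \sum_j y_j \, dx_j, \qquad \omega = d\lambda, \qquad \Omega = (-i)^{n-1} dz_1 \wedge \cdots \wedge dz_n .
\]
A real $n$-plane is special Lagrangian if $\omega$ and $\imag \Omega$ vanish on it, and it is then oriented by $\real \Omega$. Any other phase is obtained by a unitary rotation. We use two standard facts from linear algebra.
\begin{enumerate}[(L1)]
\item An isotropic $(n-1)$-plane lies in exactly one special Lagrangian plane.
\item Let $E$ be an isotropic $(n-2)$-plane, with orthonormal basis $e_1, \ldots, e_{n-2}$ and symplectic orthogonal $E^{\omega}$. The form $\Theta = \omega \pm i \imag \Omega(e_1, \ldots, e_{n-2}, \cdot, \cdot)$ descends to $E^{\omega}/E \cong \R^4$, where it is a complex symplectic form for a unique complex structure $I$. Changing the sign replaces $I$ by $-I$. The special Lagrangian planes containing $E$ correspond to the $I$-complex lines.
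\end{enumerate}

The induction forces us to work with parameters. A \emph{family} of $n$-manifolds is a manifold $N$, possibly with boundary, together with a map $b : N \to \R^m$ such that $b$ and $b|_{\del N}$ are submersions, and whose fibres have dimension $n$ and no closed components. The case $m=0$ is that of a single manifold. Maps are smooth on the total space, but differential forms, the operator $d$, Laplacians, and the word ``immersion'' refer to the fibres. We always work near compact sets, and shrink neighbourhoods without comment.

Fix a closed $1$-form $\alpha$ on $N$, taken to be zero if none is mentioned. For $F : N \to \C^n$ and $\phi : N \to \R$, define
\[
\beta = F^* \lambda - \alpha - d\phi, \qquad \Xi = F^* \imag \Omega .
\]
An immersion with $\beta = 0$ is a \emph{Lagrangian family} with \emph{potential} $\phi$ (an \emph{isotropic family}, if the fibres have dimension less than $n$). If also $\Xi = 0$, it is a \emph{special Lagrangian family}. The potential is part of the data, and statements about convergence include it. Under a variation $(V, \zeta)$ of $(F, \phi)$ we have
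\begin{equation} \label{lineq}
\dot \beta = \omega(V, dF) - da, \qquad \dot \Xi = d(F^* \iota_V \imag \Omega), \qquad \text{where } a = \zeta - \lambda(V).
\end{equation}
If $F$ is special Lagrangian then $F^* \iota_V \imag \Omega = \pm \ast \omega(V, dF)$, as in McLean~\cite{Mc}.

A \emph{chart} centred at $(F, \phi)$ consists of maps $\Psi(q,v) \in \C^n$ and $S(q,v) \in \R$, defined near the zero section of a rank $n$ bundle $\Pi \to N$ and equal to $F$ and $\phi$ on it, such that each $\Psi(q, \cdot)$ is a Lagrangian immersion with potential $S(q, \cdot)$, transverse to $F$ at $v=0$. For example, a field $\Pi$ of Lagrangian planes transverse to $F$ gives the \emph{affine chart} $\Psi = F + v$. The form $\Psi^* \lambda - \alpha - dS$ vanishes in the $v$ directions, so it defines maps $\cA(q, \cdot) : \Pi_q \to T^*_q$, where $T^*_q$ is the cotangent space of the fibre. We have $\cA(q,0) = \beta$, and the derivative $v \mapsto \omega(\del_v \Psi, dF)$ at $v = 0$ is invertible. So if $\beta$ and $du$ are small, there is a unique small section $v$ with $\cA(v) = du$. Then
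\[
F_u(q) = \Psi(q, v(q))
\]
is a Lagrangian family with potential $S(v) + u$. We write $\cN(u) = F_u^* \imag \Omega / \vol_F$. This is a second order operator involving only derivatives of $u$. By~\eqref{lineq}, its linearization at a special Lagrangian family is $\pm \Delta$.

Let $L$ be a second order elliptic operator on the fibres with no zeroth order term, and let $K \subset N$ be compact. In each fibre choose a smooth compact domain which is a relative neighbourhood of the part of $K$ in that fibre. Trivializing $b$ near it gives such domains in all nearby fibres, and on them the Dirichlet problem for $L$ is uniquely solvable. Patch the solution operators by a partition of unity on $\R^m$. We obtain an operator $G$, depending smoothly on the parameters, such that for $\mu$ supported in $K$,
\begin{equation} \label{Geq}
L G \mu = \mu \quad \text{and} \quad G\mu|_{\del N} = 0 \qquad \text{near } K.
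\end{equation}
It satisfies the Schauder and $L^q$ estimates~\cite{GT}.

Consider objects depending on a number $\delta \to 0$. We call them \emph{moderate} if each $C^k$ norm is $O(\delta^{-l})$ for some $l$, and \emph{negligible} if each $C^k$ norm is $O(\delta^l)$ for every $l$. These norms are taken on compact subsets of the total space.

\begin{lemma} \label{correctlemma}
Let $K \subset N$ be compact. For small $\delta$, the following hold on a fixed neighbourhood of $K$.
\begin{enumerate}[(i)]
\item Let $\cN_{\delta}$ come from charts converging smoothly to a chart centred at a Lagrangian family, for which $d\cN_0(0)$ is elliptic. If $e_{\delta}$ is smooth and $e_{\delta} - \cN_{\delta}(0) \to 0$ in $C^{0,1/2}$, then $\cN_{\delta}(u) = e_{\delta}$ has a smooth solution $u_{\delta}$, vanishing on $\del N$, which tends to zero in $C^{2,1/2}$ on the fibres. If $e_{\delta} - \cN_{\delta}(0)$ tends to zero smoothly, or is negligible, then the same is true of $u_{\delta}$.
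\item Let $(F_{\delta}, \phi_{\delta})$ be moderate, with induced metrics bounded below by a fixed metric, and with $\beta$ and $\Xi$ negligible. Then $(F_{\delta}, \phi_{\delta})$ differs from a special Lagrangian family by a negligible amount.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a cutoff $\chi$ equal to $1$ near $K$, and construct $G$ for its support. We solve
\begin{equation} \label{fixedeq}
\mu = \chi \big( e_{\delta} - \cN_{\delta}(G\mu) + L G \mu \big).
\end{equation}
In case (i), with $L = d\cN_0(0)$, the right side is a contraction of a small ball in $C^{0,1/2}$ on each fibre. The function $u = G\mu$ satisfies $(1-\chi) Lu + \chi(\cN_{\delta}(u) - e_{\delta}) = 0$. This equation is elliptic, so $u$ is smooth on the fibres up to $\del N$, and it depends smoothly on the parameters by the implicit function theorem. To estimate higher derivatives, differentiate~\eqref{fixedeq} in the parameters and the elliptic equation along the fibres. Inductively, the Schauder estimates bound each $C^k$ norm of $u$ by a constant times a norm of $e_{\delta} - \cN_{\delta}(0)$.

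In case (ii) the form $F_{\delta}^* \omega = d\beta$ is negligible. Use the affine chart given by the Lagrangian planes nearest to the normal planes of $F_{\delta}$, and take $e_{\delta} = 0$ and $L = \pm \Delta_{F_{\delta}}$. Then $\cN_{\delta}(0)$ and the coefficients of $d\cN_{\delta}(0) - L$ are negligible. For some $l$, the second derivative of $\cN_{\delta} : C^{2,1/2} \to C^{0,1/2}$ is $O(\delta^{-l})$ on the ball of radius $\delta^l$. The norm of $G$ is also bounded by a power of $\delta^{-1}$. Indeed, the domains are fixed, so the Poincar\'e inequality for a fixed metric gives such a bound in $L^2$, and local estimates on balls whose radius is a power of $\delta$ do the rest. Hence~\eqref{fixedeq} is a contraction of the ball of radius $\delta^{l'}$, for each large $l'$ and small $\delta$. The constants in the higher estimates are again bounded by powers of $\delta^{-1}$, so $u$ is negligible.
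\end{proof}

The next lemma replaces the Cauchy--Kovalevskaya theorem for data which are only smooth.

\begin{lemma} \label{thicklemma}
Let $\gamma : W \to \C^n$ be an isotropic family with oriented fibres of dimension $n-1$ and no boundary. Near a compact subset of $W \times \{0\}$ in $W \times \R$, it extends to a Lagrangian family $g(p,s)$ whose tangent planes along $s = 0$ are special Lagrangian. Moreover, $g$ can be chosen so that there are Lagrangian families $g_{\eta}$, with $g_{\eta} - g$ negligible as $\eta \to 0$, which are special Lagrangian for $|s| \leq \eta$.
\end{lemma}
\begin{proof}
By (L1) there is a unit normal field $\nu$ completing the tangent planes of $\gamma$ to special Lagrangian planes. Put $F = \gamma + s\nu$, and extend the potential by $\del_s \phi = \lambda(\del_s F)$. Then $\beta$ vanishes at $s=0$ and $\del_s \beta = \iota_{\del_s} F^* \omega = O(s)$, so $\beta = O(s^2)$. In an affine chart we therefore have $F_0 = F + O(s^2)$ and $\cN(0) = O(s)$.

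Suppose that $u = O(s^3)$ and $\cN(u) = O(s^k)$ with $k \geq 1$. Adding $a(p) s^{k+2}$ to $u$ changes $\cN(u)$ by $\pm (k+2)(k+1) a s^k + O(s^{k+1})$. By induction and Borel's lemma we find $g = F_u$ for which $g^* \imag \Omega$ vanishes to infinite order at $s=0$. Now take a chart centred at $g$, and a cutoff $\chi$ equal to $1$ on $[-1,1]$. The function $\chi(s/\eta) \cN(0)$ is negligible, so we can apply Lemma~\ref{correctlemma}(i) with $e_{\eta} = (1 - \chi(s/\eta)) \cN(0)$.
\end{proof}

\section{Twisting at the boundary} \label{twistsec}

In this section $n \geq 2$ and $(f, \phi)$ is a special Lagrangian family on $N$. Let $\Sigma \subset \del N$ be an open set near which $\alpha = 0$. Suppose that $\Sigma$ carries functions $\sigma = (\sigma_1, \ldots, \sigma_{n-2})$ and $h$ which together are local coordinates on each of its fibres. Fix compact sets $K \subset N$ and $C \subset K \cap \Sigma$. For $p \in \Sigma$, let $E_p$ be the isotropic plane spanned by the vectors $\del_{\sigma_j} f(p)$.

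We regard $\Sigma \times \C$ as a family over $(b,h)$. Its fibres, which we call \emph{sheets}, have dimension $n$ and coordinates $(\sigma, w)$. A Lagrangian family $(g, \psi)$ on an open subset of $\Sigma \times \C$ is \emph{attached to $f$} along a section $w = w_0(p)$ if
\[
g(p, w_0(p)) = f(p), \qquad \psi(p, w_0(p)) = \phi(p),
\]
and the tangent planes of $g$ and $f$ at these points meet exactly in $E_p$. If both planes are special Lagrangian, then by (L1) the last condition just says that they are distinct.

We first show that if the sheets move a little, then $f$ can be made to follow them.

\begin{lemma} \label{refitlemma}
Let $g$ be attached to $f$ along $w=0$, and let $g_{\delta} \to g$ be Lagrangian families converging smoothly near $C \times \{0\}$. Then there are special Lagrangian families $f_{\delta} \to f$ near $K$, and sections $w_{\delta} \to 0$ near $C$, such that $g_{\delta}$ is attached to $f_{\delta}$ along $w_{\delta}$. If $g_{\delta} - g$ is negligible, then so is $w_{\delta}$.
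\end{lemma}
\begin{proof}
Write $g_0 = g$. If we allow $h$ to vary as well as $\sigma$ and $w$, then
\begin{equation} \label{meq}
g_{\delta}^* \lambda - d\psi_{\delta} = m_{\delta} \, dh
\end{equation}
for a function $m_{\delta}$. Along $w=0$ we have $m_0 = 0$, and differentiating~\eqref{meq} gives $\del_w m_0 = \omega(\del_w g, \del_h f)$. This is nonzero, since $\del_h f$ is $\omega$-orthogonal to $E_p$ but is not tangent to the Lagrangian sheet. So for each $p$ near $C$ the equation $m_{\delta}(p, \cdot) = 0$ defines a short arc. Let $c_{\delta, p}$ be its image under $g_{\delta}(p, \cdot)$. The arc $c_{0,p}$ passes through $f(p)$ and is not tangent to $f$ there.

Choose a field $\Pi$ of Lagrangian planes on $N$, transverse to $f$, with $\Pi_p$ tangent to $c_{0,p}$ for $p \in \Sigma$ near $C$. This is possible because at each point the choices form an affine space. The splitting of $\C^n$ into $\Pi_q$ and the tangent plane of $f$, with origin at $f(q)$, identifies $\C^n$ with $T^* \Pi_q$. In a linear splitting $v = (v_1, v')$ of $\Pi_p$ whose first axis is tangent to $c_{0,p}$, the arc $c_{\delta,p}$ is a covector field $(\xi_1, \xi')(v_1)$ along a curve $v' = a(v_1)$. It lies in the graph of the differential of
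\[
\Gamma_{\delta,p}(v) = \int_0^{v_1} (\xi_1 + \xi' \cdot \dot a) + \xi'(v_1) \cdot (v' - a(v_1)).
\]
Extend these functions to all $q \in N$ using a collar and a fixed cutoff. The graphs of $d\Gamma_{\delta,q}$ define charts $\Psi_{\delta}$ converging to a chart centred at $f$. Both $S_{\delta}(p,\cdot)$ and $\psi_{\delta}$ are primitives of $\lambda$ along $c_{\delta,p}$, so we can normalize $S_{\delta}$ to make them agree.

By~\eqref{meq}, the form $\Psi_{\delta}^* \lambda - dS_{\delta}$ now vanishes on the union of the arcs. Thus the local diffeomorphism $\cA_{\delta}(p, \cdot)$ maps the arc into the conormal line of $\del N$, and for small $\delta$ its image contains a fixed neighbourhood of zero in that line. Consequently, if $u$ is small and vanishes on $\del N$, then $F_u(p)$ lies on $c_{\delta,p}$ and its potential there equals $\psi_{\delta}$. The result follows from Lemma~\ref{correctlemma}(i) with $e_{\delta} = 0$.
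\end{proof}

The model for the next theorem is the holomorphic curve $\zeta \mapsto (\zeta, e^{\zeta/\delta})$, for $\real \zeta \leq 0$. Away from its boundary it is very close to the half-plane $(\zeta, 0)$, while near the boundary it spirals through the unit discs attached at the points $(ih, 0)$. Let $D \subset \C$ be the closed unit disc.

\begin{thm} \label{twistthm}
Let $g$ be a special Lagrangian family near $C \times D$, attached to $f$ along $w=0$. Let $U$ be an open neighbourhood of $C$ in $N$, and let $\eps > 0$. For small $\delta$ there are special Lagrangian families $f_{\delta}$ near $K$ such that:
\begin{enumerate}[(a)]
\item $f_{\delta} \to f$ smoothly on $K \setminus U$;
\item on $K$, the difference $f_{\delta} - f$ is within $\eps$ of the convex hull of the vectors $g(p,w) - f(p)$, for $p$ near $C$ and $w \in D$;
\item for $p \in C$, the point $f_{\delta}(p)$ is within $\eps$ of $g(\{p\} \times \del D)$.
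\end{enumerate}
\end{thm}
\begin{proof}
We construct a formal solution to all orders in $\delta$, and then apply Lemma~\ref{correctlemma}(ii).

\medskip
(\emph{Coordinates.}) By (L2), the tangent planes of $f$ and $g$ give two distinct complex lines in $E_p^{\omega}/E_p$. Choose the sign in (L2) so that $-I \del_h f$ points out of $N$. Then choose a fibre-preserving collar $(p,r)$, with $r \leq 0$, such that $\del_h f = I \del_r f$ modulo $E_p$ along $\Sigma$. After reparametrizing the discs $\{p\} \times D$, possibly reversing their orientation, we may assume that $d_w g(p,0) : \C \to E_p^{\omega}/E_p$ is complex linear. Since the two lines are distinct,
\begin{equation} \label{ceq}
\Theta \big( \del_r f(p), \, d_w g(p,0) \xi \big) = c(p) \, \xi \qquad \text{with } c(p) \neq 0.
\end{equation}
Fix a compact neighbourhood $C_1$ of $C$ in $\Sigma$ over which $g$ is defined, and $r_0 > 0$ with $C_1 \times [-r_0, 0] \subset U$. We enlarge $K$ to contain this set. All terms below are constructed near $K$ or near $C_1 \times D$. Write $w = e^{\tau + i\theta}$. At the end we will substitute
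\begin{equation} \label{subeq}
\tau = r/\delta, \qquad \theta = h(p)/\delta .
\end{equation}

\medskip
(\emph{Formal series.}) Let $\cE^k$ be the space of smooth functions of $(p,w)$, for $w \neq 0$, all of whose derivatives in $p, \tau, \theta$ are $O(|w|^{k'})$ for every $k' < k$. Then $\cE^j \cE^k \subset \cE^{j+k}$ and $\tau \cE^k \subset \cE^k$. A function which is smooth across $w=0$ lies in $C^{\infty}(\Sigma) + \cE^1$.

We consider formal power series in $\delta$ whose coefficients are sums of an \emph{outer part}, which is a smooth function or form on $N$, and a \emph{layer part}, which is a function in $\cE^1$ or a form in $d\sigma, d\tau, d\theta$ with coefficients in $\cE^1$. The \emph{inner expansion} of such a series is obtained by substituting $r = \delta \tau$, $dr = \delta \, d\tau$, $dh = \delta \, d\theta$ in the outer part and expanding in $\delta$, leaving $p$ and the layer part alone. To multiply an outer term by a layer term, we first expand the outer term in this way, so the product is a layer series. On layer parts and on inner expansions we put
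\[
d = d_0 + \delta \, d\theta \wedge \del_h,
\]
where $d_0$ is the exterior derivative of the sheets. Inner expansion commutes with products and with $d$. In particular a formal pair $(F, \Phi)$ has formal errors $\beta$ and $\Xi$. We begin with
\begin{equation} \label{starteq}
F = f + \big( g(p,w) - g(p,0) \big), \qquad \Phi = \phi + \big( \psi(p,w) - \psi(p,0) \big).
\end{equation}
The outer errors vanish. The inner expansion is $(g, \psi) + O(\delta)$, so the layer errors are $O(\delta)$. For $k \geq 1$, consider the following condition:
\begin{quote}
$(\ast_k)$ \ Both errors are $O(\delta^k)$, and the coefficients $\beta^{\ell}_k$ and $\Xi^{\ell}_k$ of $\delta^k$ in their layer parts satisfy $\beta^{\ell}_k(\del_{\tau}), \ \beta^{\ell}_k(\del_{\theta}), \ \Xi^{\ell}_k(\del_{\sigma}, \del_{\tau}, \del_{\theta}) \in \cE^2$.
\end{quote}
Here $\del_{\sigma}$ stands for the list of the $\del_{\sigma_j}$. We improve~\eqref{starteq} by alternating two steps, starting with the first for $k=0$.

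\medskip
(\emph{First step: from errors $O(\delta^{k+1})$ to $(\ast_{k+1})$.}) Let $\varrho \in \cE^1$ be the coefficient of $\delta^{k+1}$ in the layer part of
\[
F^* \omega(\del_{\tau}, \del_{\theta}) \pm i \, |\del_{\sigma_1} f \wedge \cdots \wedge \del_{\sigma_{n-2}} f|^{-1}(p) \ \Xi(\del_{\sigma}, \del_{\tau}, \del_{\theta}),
\]
with the same sign as in $\Theta$. Suppose that $F$ contains a layer term $\delta^k Y$, where $Y \equiv d_w g(p,0) \xi$ modulo $\cE^2$ and $\xi \in \cE^1$ is complex valued. Any product of two layer terms lies in $\cE^2$. The $\tau$ and $\theta$ derivatives of the outer part of $F$ are $\delta \del_r f + O(\delta^2)$ and $\delta \del_h f + O(\delta^2)$. So by~\eqref{ceq} the contribution of $Y$ to $\varrho$ is, modulo $\cE^2$,
\begin{equation} \label{creq}
\Theta \big( \del_r f, \, d_w g(p,0) \del_{\theta} \xi \big) + \Theta \big( d_w g(p,0) \del_{\tau} \xi, \, I \del_r f \big) = -i c \, (\del_{\tau} + i \del_{\theta}) \xi .
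\end{equation}
If $k=0$, the only layer term is the one in~\eqref{starteq}, for which $\xi = w$. Hence $\varrho \in \cE^2$ already.

If $k \geq 1$, we add $\delta^k (d_w g(p,w) \xi, \, d_w \psi(p,w) \xi)$ to $(F, \Phi)$. This is an infinitesimal reparametrization of the sheets, so the errors remain $O(\delta^{k+1})$. By~\eqref{creq} and Lemma~\ref{appendixlemma}, we can choose $\xi \in \cE^1$ so that the new $\varrho$ lies in $\cE^2$.

In either case, the imaginary part of $\varrho$ gives the condition on $\Xi^{\ell}_{k+1}$. Now add $\delta^{k+1} \int_{-\infty}^{\tau} \beta^{\ell}_{k+1}(\del_{\tau})$ to $\Phi$. The integral is in $\cE^1$, and afterwards $\beta^{\ell}_{k+1}(\del_{\tau}) = 0$. Since $d\beta = F^* \omega$, we then have $\del_{\tau} \big( \beta^{\ell}_{k+1}(\del_{\theta}) \big) = \real \varrho$. Integrating from $-\infty$ gives $\beta^{\ell}_{k+1}(\del_{\theta}) \in \cE^2$. Thus $(\ast_{k+1})$ holds.

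\medskip
(\emph{Second step: from $(\ast_k)$ to errors $O(\delta^{k+1})$.}) Let $\beta^o, \Xi^o$ be the coefficients of $\delta^k$ in the outer errors. The coefficients of $\delta^k$ in the inner expansions of the errors are
\[
\beta^i = \sum_j \beta^o(\del_{\sigma_j})|_{r=0} \, d\sigma_j + \beta^{\ell}_k, \qquad \Xi^i = \Xi^{\ell}_k .
\]
Recall that $d\tau + i \, d\theta = dw/w$. So $(\ast_k)$ says that, in the smooth coframe $d\sigma, dw, d\bar w$, the coefficients of $\beta^i$ lie in $C^{\infty}(\Sigma) + \cE^1$ and that of $\Xi^i$ lies in $\cE^0$. Hence
\[
\pm \, d_0 \ast (d_0 a^i - \beta^i) + \Xi^i = 0
\]
is a Poisson equation on the sheets, in the metric induced by $g$, with source in $\cE^0$. Let $a^i$ be the solution given by Lemma~\ref{appendixlemma}, and define a normal field $V^i$ along the sheets by $\omega(V^i, d_0 g) = d_0 a^i - \beta^i$. Both $a^i$ and $V^i$ lie in $C^{\infty}(\Sigma) + \cE^1$. Next use~\eqref{Geq} to find a smooth solution on $N$ of
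\[
\pm \, d \ast (d a^o - \beta^o) + \Xi^o = 0, \qquad a^o(p) = a^i(p,0) \quad \text{for } p \in \Sigma \text{ near } C_1,
\]
and define a normal field $V^o$ along $f$ by $\omega(V^o, df) = da^o - \beta^o$.

By the boundary condition, $V^o(p) - V^i(p,0)$ is $\omega$-orthogonal to $E_p$. But $E_p^{\omega}$ is the sum of the tangent planes of $f$ and $g$. So after adding smooth tangent fields to $V^o$ and $V^i$, which affects none of the equations, we have $V^o(p) = V^i(p,0)$. The functions $\zeta^o = a^o + \lambda(V^o)$ and $\zeta^i = a^i + \lambda(V^i)$ then match in the same way. Add to $(F, \Phi)$ the term of order $\delta^k$ with outer part $(V^o, \zeta^o)$ and layer part $(V^i, \zeta^i) - (V^i, \zeta^i)|_{w=0}$. Applying~\eqref{lineq} to $f$ and to $g$, we see that the coefficient of $\delta^k$ now vanishes in the outer errors and in the inner expansions of the errors. Hence it vanishes in the layer errors too.

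\medskip
(\emph{Summation.}) Each coefficient is changed only finitely often, so we obtain a formal solution of $\beta = \Xi = 0$ with leading term~\eqref{starteq}. Choose cutoffs $\chi_1(p)$, equal to $1$ near $C$ and supported in the interior of $C_1$, and $\chi_2(r)$, equal to $1$ near $0$ and supported in $(-r_0, 0]$. Sum the series by Borel's lemma, multiply the layer part by $\chi_1 \chi_2$, and substitute~\eqref{subeq}. This gives a moderate pair $(F_{\delta}, \Phi_{\delta})$, with
\begin{equation} \label{approxeq}
F_{\delta} = f + \chi_1 \chi_2 \big( g(p, e^{(r + ih)/\delta}) - f(p) \big) + O(\delta)
\end{equation}
uniformly. Choose a small function $\kappa(p) \geq 0$, supported in the interior of $C_1$, which is zero on $C$ and positive on the support of the differential of $\chi_1$ in all the variables $p$. Let $N' \subset N$ be obtained by replacing $r \leq 0$ with $r \leq -\kappa(p)$. On $N'$, wherever $\chi_1 \chi_2$ is not locally constant, $r$ is bounded away from zero and the layer part is negligible. The Taylor remainders in our formal products are also harmless, because $r^l Y = \delta^l \tau^l Y$ with $\tau^l Y \in \cE^1$ for $Y \in \cE^1$, and each derivative costs only a factor $\delta^{-1}$. Therefore the true errors $\beta$ and $\Xi$ are negligible on $N'$.

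We must check that the induced metrics are bounded below. Consider a convergent sequence of points of $N'$, with $\delta \to 0$, and pass to subsequences. If $r$ stays away from zero, or the points lie outside the support of the cutoff, then $dF_{\delta} \to df$. Otherwise $r \to 0$ and the cutoff equals $1$. If $w$ stays away from zero, then the vectors $\del_{\sigma} F_{\delta}$, $\delta \del_r F_{\delta}$, $\delta \del_h F_{\delta}$ converge to the independent vectors $\del_{\sigma} g$, $\del_{\tau} g$, $\del_{\theta} g$. If $w \to 0$, then $\del_{\sigma} F_{\delta} \to \del_{\sigma} f$, while
\[
\delta \del_r F_{\delta} = \delta \del_r f + d_w g(p,0) w + o(\delta + |w|), \qquad \delta \del_h F_{\delta} = \delta \del_h f + d_w g(p,0) (iw) + o(\delta + |w|).
\]
After division by $\delta + |w|$, these two vectors converge to limits which modulo $E_p$ have the form $v$ and $Iv$. Here $v \neq 0$ because the two complex lines are distinct. In every case $dF_{\delta}$ is bounded below.

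So Lemma~\ref{correctlemma}(ii) applies on $N'$. Let $f_{\delta}$ be the resulting special Lagrangian family, pulled back by the diffeomorphism $(p,r) \mapsto (p, r - \kappa(p) \chi_2(r))$ from $N$ to $N'$. This diffeomorphism is the identity on $C$ and outside $U$. Thus (a) holds, and if $\kappa$ was chosen small enough then (b) and (c) follow from~\eqref{approxeq}.
\end{proof}

\section{Moving a piece of the boundary far away} \label{facesec}

To make use of Theorem~\ref{twistthm} we need sheets whose boundaries are far from the origin. If $h = x_n$, we can look for products of a line with a special Lagrangian in $\C^{n-1}$, and use induction on $n$. In general $x_n$ has critical points on the boundary. We get around this by changing the tangent directions of the boundary one at a time.

By a \emph{frame field} we mean a smooth map whose values are lists of $n-1$ independent vectors in $\R^n$. It is \emph{graphical} if the projection $(x_2, \ldots, x_n)$ takes each list to a basis of $\R^{n-1}$. A \emph{move} replaces one member of the list by another smooth $\R^n$-valued function, in such a way that at each point the new list, together with a normal vector to the old list, is a basis of $\R^n$. A frame field has \emph{length at most $l$} near a compact set if $l$ moves make it graphical there. This condition is preserved by pullback and by $C^0$-small perturbation.

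\begin{rmk} \label{lengthrmk}
Near a simplex, every frame field has finite length. Indeed, the space of $(n-1)$-frames in $\R^n$ is connected, so the field is homotopic to a constant graphical one. Subdivide the homotopy finely, and change one vector at a time.
\end{rmk}

Define the convex cone
\[
P = \{ x + iy \in \C^n : \ x_2 = \cdots = x_n = 0, \ y_1 \geq 0 \}.
\]
A displacement in $P$ preserves $x_2, \ldots, x_n$ and does not decrease $y_1$.

\begin{prop} \label{faceprop}
Let $f : N \to \C^n$ be a special Lagrangian family, with $n \geq 1$. Let $K \subset N$ and $C \subset K \cap \del N$ be compact, with $\alpha = 0$ near $C$. Suppose that near $C$ there are functions $H_1, \ldots, H_{n-1}$, which are local coordinates on the fibres of $\del N$, such that the vectors $\del (x \circ f) / \del H_j$ form a frame field of finite length. Then for every $R > 0$ and every open neighbourhood $U$ of $C$, there is a sequence of special Lagrangian families $f_k$ near $K$ such that:
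\begin{enumerate}[(a)]
\item $f_k \to f$ smoothly on $K \setminus U$;
\item $\dist(f_k - f, P) \to 0$ uniformly on $K$;
\item $|f_k| > R$ on $C$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $n$ and, for fixed $n$, on the length $l$. The number of parameters is arbitrary throughout. If $n=1$, then on each fibre $y_1$ is locally constant and $x_1$ is a local coordinate. Add to $x_1$ a function supported in $U$ which is large in absolute value on $C$, and which is monotone along a collar in the same direction as $x_1$. Add $y_1$ times this function to the potential. This proves the case $n=1$.

Let $n \geq 2$. Fix $\eps > 0$ and a small compact neighbourhood $C_1$ of $C$ in $\del N$, and write $w = t + is$. We will choose coordinates $(\sigma, h)$ as in Section~\ref{twistsec}, and construct:
\begin{itemize}
\item a Lagrangian family $g$ attached to $f$ along $w=0$, and a number $t_0 > 0$;
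\item Lagrangian families $g_{\eta}$, special Lagrangian for $|s| \leq \eta$, with $g_{\eta} - g$ negligible;
\item for each small $\eta$, special Lagrangian families $g_{\eta,k}$ on $C_1 \times Q$, where $Q = \{ |t| \leq t_0, \, |s| \leq \eta \}$, which converge smoothly to $g_{\eta}$ on $|s| \leq \eta/2$ as $k \to \infty$, and which for large $k$ satisfy
\end{itemize}
\begin{equation} \label{sheetseq}
|g_{\eta,k}| > R \ \text{ on } C_1 \times \del Q, \qquad \dist \big( g_{\eta,k}(p,w) - f(p), P \big) < 3\eps \ \text{ on } C_1 \times Q .
\end{equation}

\medskip
(\emph{The case $l=0$.}) We can take $\sigma = (x_2, \ldots, x_{n-1}) \circ f$ and $h = x_n \circ f$. Since $x_n$ is constant on the fibres of $(b,h)$, the map $\gamma = (z_1, \ldots, z_{n-1}) \circ f|_{\del N}$ is an isotropic family in $\C^{n-1}$ over $(b,h)$, with potential $\phi$. Let $g'(p,s)$ and $g'_{\eta}(p,s)$ be given by Lemma~\ref{thicklemma}. For small $\eta$, the frame field of $g'_{\eta}$ on the boundary $s = \pm \eta$ is graphical. Apply the proposition in dimension $n-1$ to $g'_{\eta}$ on $\{|s| \leq \eta\}$, with the compact sets $C_1 \times [-\eta, \eta]$ and $C_1 \times \{\pm \eta\}$ and the neighbourhood $\{|s| > \eta/2\}$. This gives a sequence $g'_{\eta,k}$. Put
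\[
g(p,t,s) = \big( g'(p,s), \, z_n(f(p)) + it \big),
\]
with the same potential as $g'$, and define $g_{\eta}$ and $g_{\eta,k}$ in the same way. By our choice of phase, the product of a special Lagrangian in $\C^{n-1}$ with a line in the $y_n$ direction is special Lagrangian. The vector $\del_{y_n}$ is tangent to the sheets, but not to $f$, since $\omega(\del_{y_n}, \del_h f) = 1$. So $g$ is attached to $f$. If $t_0 > R + \max_{C_1} |f|$ and $\eta$ is small, then~\eqref{sheetseq} holds.

\medskip
(\emph{The case $l \geq 1$.}) Write $f(p) = x(p) + iy(p)$. Name the coordinates $H_j$ as $(\sigma, h)$, so that the first move replaces $\del_h x$ by a vector $v(p)$. Let $\nu(p)$ be a unit normal to the original frame. The map
\[
X(p,t,s) = x(p) + t v(p) + s \nu(p)
\]
is a local diffeomorphism from each sheet to $\R^n$, near $w=0$. So any function $u(p,t,s)$ has a gradient, defined by $du = \nabla u \cdot dX$, and $X + i \nabla u$ is a Lagrangian family with potential $u$. Take
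\[
u_0 = \phi(p) + y(p) \cdot (t v + s \nu) + \tfrac12 \Lambda t^2 .
\]
Then $X + i \nabla u_0 = f(p)$ at $w=0$. There $\nabla t$ is orthogonal to $\del_{\sigma} x$ and $\nu$, and hence not to $\del_h x$. So we can fix the constant $\Lambda$ so large that
\begin{equation} \label{transeq}
\omega \big( \del_t (X + i \nabla u_0), \, \del_h f \big) \neq 0 \qquad \text{at } w = 0.
\end{equation}
Next fix $t_0$ so small that, for $|t| \leq 2t_0$ and $s=0$, we have $|X + i \nabla u_0 - f(p)| < \eps$ and the frame field $(\del_{\sigma} X, \del_t X)$ has length at most $l-1$.

We now make $y_1$ large on the set $Z = C_1 \times \{t = \pm t_0, \, s = 0\}$, without decreasing it much anywhere. Let $\del_1$ be the vector field on the sheets corresponding under $X$ to $\del / \del x_1$, and let $d$ be the dimension of the total space. The conditions $t = \pm t_0$ and $\del_1 t = \cdots = \del_1^d t = 0$ have codimension $d+1$ in the space of $d$-jets of the function $t$. By Thom transversality, after a small change of the coordinate $t$ near $t = \pm t_0$ (keeping the maps $X$ and $u_0$), they hold at no point of $Z$. Then $Z$ meets each integral curve of $\del_1$ in a discrete set.

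Cover $Z$ by finitely many flow boxes for $\del_1$ contained in $\{|t| > t_0/2\}$. Choose functions $\chi_j \geq 0$ supported in them with $\sum \chi_j = 1$ on $Z$, and smooth functions $\mu_k$ equal to $1$ on $Z$ and decreasing to its characteristic function. In the $j$th box let $\rho_{j,k}$ be the integral of $\mu_k$ along the flow lines, starting from one end. By Dini's theorem $\rho_{j,k} \to 0$ uniformly, so
\[
\del_1 \sum_j \chi_j \rho_{j,k} = \mu_k \sum_j \chi_j + o(1).
\]
Multiplying by a large constant and then taking $k$ large, we obtain a function $\rho$, vanishing near $t=0$, such that $\del_1 \rho > -\eps$ everywhere and $\del_1 (u_0 + \rho) > R$ on $Z$.

Let $\gamma(p,t)$ be the restriction of $X + i \nabla(u_0 + \rho)$ to $s=0$. This isotropic family satisfies
\[
y_1 \circ \gamma > R \ \text{ on } Z, \qquad \dist(\gamma(p,t) - f(p), P) < 2\eps .
\]
Let $g$ and $g_{\eta}$ be its extensions from Lemma~\ref{thicklemma}. By~\eqref{transeq} the tangent planes of $g$ and $f$ are distinct, so $g$ is attached to $f$. For small $\eta$, the frame field of $g_{\eta}$ on $s = \pm \eta$, in the coordinates $(\sigma, t)$, is close to $(\del_{\sigma} X, \del_t X)$. So it has length at most $l-1$. Apply the induction hypothesis to $g_{\eta}$ on $\{|s| \leq \eta\}$, with the compact sets $C_1 \times Q$ and $C_1 \times \{|t| \leq t_0, \, s = \pm \eta\}$ and the neighbourhood $\{|s| > \eta/2\}$. This gives $g_{\eta,k}$. On the sides $s = \pm \eta$ of $Q$ we have $|g_{\eta,k}| > R$ by (c). On the sides $t = \pm t_0$ we have $y_1 > R$ by (b), for small $\eta$ and large $k$. The second part of~\eqref{sheetseq} also follows from (b), since $P + P = P$.

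\medskip
(\emph{Conclusion in both cases.}) By Lemma~\ref{refitlemma}, there are special Lagrangian families $f_{\eta} \to f$ to which $g_{\eta}$ is attached near $C$ along a \emph{negligible} section. For small $\eta$ this section lies in the disc $|w| < \eta/2$. Fix such an $\eta$. Apply Lemma~\ref{refitlemma} again, after translating $w$, to obtain $f_{\eta,k} \to f_{\eta}$ to which $g_{\eta,k}$ is attached along a section in the same disc. Fix a large $k$. Round the corners of $Q$ to obtain a slightly smaller smooth disc on whose boundary $|g_{\eta,k}| > R$, and parametrize it by $D$, depending on $p$, so that the section becomes $w=0$.

Now apply Theorem~\ref{twistthm} to $f_{\eta,k}$ and $g_{\eta,k}$. The resulting special Lagrangian family is as close as we like to $f$ on $K \setminus U$, and has norm greater than $R$ on $C$. Since $P$ is convex,~\eqref{sheetseq} shows that its difference from $f$ is within $5\eps$ of $P$. Letting $\eps \to 0$ completes the induction.
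\end{proof}

\section{Proper special Lagrangian immersions} \label{propersec}

From now on $n \geq 2$ and there are no parameters. A \emph{formal differential} on an $n$-manifold $M$ is a bundle monomorphism $T : TM \to M \times \C^n$ whose images are special Lagrangian planes. Homotopies are taken through formal differentials. Given a closed $1$-form $\alpha$, we say that a Lagrangian immersion $f$ has \emph{Liouville class} $[\alpha]$ if $f^* \lambda - \alpha$ is exact on its domain.

We need the holonomic approximation theorem~\cite[Theorem 13.4.1]{EM}, in its relative form. Let $\mathcal R$ be a locally integrable and microflexible differential relation. Let $\mathsf F$ be a section of $\mathcal R$ near a compact polyhedron $A$ of positive codimension, holonomic near a subpolyhedron $B$. Then there are an arbitrarily $C^0$-small diffeotopy, fixed near $B$, and a holonomic section of $\mathcal R$ near the image of $A$, which is arbitrarily $C^0$-close to $\mathsf F$ and equal to $\mathsf F$ near $B$. The relation defining Legendrian immersions satisfies these hypotheses~\cite[Chapters 13 and 16]{EM}. Hence so does the relation $f^* \lambda = \alpha + d\phi$ for immersions $f$, since the hypotheses are local and $\alpha$ is locally exact.

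\begin{lemma} \label{spinelemma}
Let $M$ be an open $n$-manifold, $N \subset M$ a smooth compact domain, and $A \subset M \setminus \operatorname{int} N$ a compact polyhedron of positive codimension, both being subcomplexes of a smooth triangulation. Let $f : M \to \C^n$ be a smooth map and $T$ a formal differential. Suppose that near $N$ the map $f$ is a special Lagrangian immersion of class $[\alpha]$ with $df = T$. Then there is a special Lagrangian immersion $f'$ of class $[\alpha]$ near $N \cup A$, which is arbitrarily close to $f$ smoothly on $N$ and uniformly on $A$, and whose tangent planes are arbitrarily close to the images of $T$. Moreover $df'$ is homotopic to $T$ by a homotopy which is small on $N$.
\end{lemma}
\begin{proof}
Apply holonomic approximation with $B = A \cap N$, and compose with the diffeotopy. We get a Lagrangian immersion $f'$ of class $[\alpha]$ near $N \cup A$, equal to $f$ near $N$, whose values and tangent planes are as close as we like to those prescribed. In particular its angle $\vartheta$, defined by $f'^* \Omega = e^{i\vartheta} \vol$, is as small as we like. We remove $\vartheta$ near the simplices of $A$ one at a time, in order of increasing dimension, using the affine chart given by the normal planes of the current immersion.

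Let $\Delta$ be the next simplex. Then $\vartheta$ vanishes near $N$ and near the earlier simplices, which include $\del \Delta$. Choose a function $t$ with $t=0$ and $|dt| = 1$ on $\Delta$, and put $u = \frac12 a t^2 \chi(t/\eta)$. Here $\chi$ is a fixed cutoff and $a$ is supported near a compact subset of the interior of $\Delta$. Along $\Delta$, passing to $F_u$ rotates the tangent vector $\nabla t$ in its complex line through the angle $\pm \arctan a$. So taking $a = \mp \tan \vartheta$ on $\Delta$ makes the new angle vanish on $\Delta$. As $\eta \to 0$ we have $du \to 0$, while $|\nabla^2 u|$ is at most a fixed multiple of $\max |a|$, plus $o(1)$. Thus the tangent planes move by at most a fixed multiple of $\max |\vartheta|$.

Centre the chart at this new immersion, and let $\chi_{\eta}$ be a cutoff equal to $1$ near $\Delta$, supported within distance $\eta$ of it, with $|d\chi_{\eta}| = O(\eta^{-1})$. Since $\cN(0) = 0$ on $\Delta$, the function $\chi_{\eta} \cN(0)$ is $O(\eta)$ in $C^0$ and bounded in $C^1$, so it tends to zero in $C^{0,1/2}$. Lemma~\ref{correctlemma}(i), with $e_{\eta} = (1 - \chi_{\eta}) \cN(0)$, gives a $C^1$-small perturbation which is special Lagrangian near $\Delta$, near $N$, and near the earlier simplices. On $N$ it is smoothly small, by interior estimates.

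The number of simplices was fixed at the start, so the total change in the tangent planes is as small as we like. Each step is a homotopy through Lagrangian monomorphisms of small angle $\vartheta$, and multiplying by $e^{-i\vartheta/n}$ makes it a homotopy of formal differentials.
\end{proof}

\begin{prop} \label{pushprop}
Let $N$ be a smooth compact domain in an open $n$-manifold, and let $N' = N \cup (\del N \times [0,1])$ be obtained by adding a collar. Let $f$ be a special Lagrangian immersion of class $[\alpha]$ near $N$, with $|f| > R_0 \geq 0$ on $\del N$. Then for every $R$ there is a special Lagrangian immersion $f'$ of $N'$, of class $[\alpha]$, which is arbitrarily close to $f$ smoothly on $N$ and satisfies
\[
|f'| > R_0 \ \text{ on } N' \setminus \operatorname{int} N, \qquad |f'| > R \ \text{ on } \del N' .
\]
\end{prop}
\begin{proof}
The group $\mathrm{SU}(n)$ preserves $\omega$, $\Omega$, the norm, and Liouville classes. For each $p \in \del N$, it gives coordinates in which
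\begin{equation} \label{coordeq}
x_n \circ f > R_0, \qquad y_1 \circ f > 0, \qquad d(x \circ f) \text{ is invertible}
\end{equation}
at $p$. Indeed, the first two conditions define a nonempty open subset of $\mathrm{SU}(n)$, by transitivity on spheres, and the third fails only on a proper analytic subset. Triangulate $\del N$ so finely, and take $t_0 > 0$ so small, that each $(n-1)$-simplex $\Delta$ has coordinates in which~\eqref{coordeq} holds on all of $\Delta \times [0,t_0]$.

Extend the collar slightly beyond $t=1$. Choose a function $\kappa(t) \in [0,t_0]$ equal to $t$ near $0$, and a function $m(t) \geq 1$ equal to $1$ near $0$ with $m(1)$ large. On the collar consider the map $m(t) f(p, \kappa(t))$ and the formal differential $df_{(p, \kappa(t))}$, where tangent spaces are identified by the product structure. Let $A$ be the product of the $(n-2)$-skeleton of $\del N$ with $[0,1]$. Lemma~\ref{spinelemma} gives a special Lagrangian immersion $f_1$ on a neighbourhood of $N \cup A$. If this neighbourhood is small, then on its part over $\Delta$, in the coordinates of $\Delta$, the first and third conditions in~\eqref{coordeq} hold for $f_1$, and $y_1 \circ f_1 > R$ where $t=1$.

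Choose a smooth function $\rho : \del N \to (0,1]$, equal to $1$ near the skeleton, such that $N_1 = N \cup \{ t \leq \rho(p) \}$ lies in this neighbourhood. For each $\Delta$, let $U_{\Delta}$ be the part of $N_1 \setminus N$ over the interior of $\Delta$. These open sets are disjoint. Let $C_{\Delta}$ be the graph of $\rho$ over a slightly smaller simplex, outside which $\rho = 1$ on $\Delta$. Then $y_1 \circ f_1 > R$ on the closure of the rest of $U_{\Delta} \cap \del N_1$.

Since $x \circ f_1$ is an immersion near the simplex $C_{\Delta}$, its frame field there has finite length by Remark~\ref{lengthrmk}. After changing $\alpha$ by an exact form, we may assume that $\alpha = 0$ near $C_{\Delta}$. Apply Proposition~\ref{faceprop} in the coordinates of $\Delta$, with $K = N_1$, $C = C_{\Delta}$ and $U = U_{\Delta}$. By (b), the new immersion still has $x_n > R_0$ on the closure of $U_{\Delta}$, and $y_1 > R$ on the closure of $(U_{\Delta} \cap \del N_1) \setminus C_{\Delta}$. By (c), it has norm greater than $R$ on $C_{\Delta}$. By (a), the conditions over the other simplices persist. So we can treat the simplices in turn. Finally, identify $N'$ with $N_1$ by a diffeomorphism fixed near $N$.
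\end{proof}

We say that a compact set $K \subset M$ has \emph{no holes} if no component of $M \setminus K$ is relatively compact. We can now prove our main results.

\begin{thm} \label{rungethm}
Let $M$ be a connected noncompact $n$-manifold without boundary, $n \geq 2$, with a formal differential $T$ and a closed $1$-form $\alpha$. Let $K \subset M$ be a smooth compact domain with no holes, possibly empty or disconnected. Let $f$ be a special Lagrangian immersion near $K$, of Liouville class $[\alpha]$, with $df$ homotopic to $T$ there. Then $f$ can be approximated smoothly on $K$ by \emph{proper} special Lagrangian immersions $F : M \to \C^n$ of Liouville class $[\alpha]$, with $dF$ homotopic to $T$.
\end{thm}
\begin{proof}
If $K$ is empty, replace it by a small ball immersed in a plane. After a translation, $f \neq 0$ on $\del K$. Exhaust $M$ by smooth compact domains $K = K_0 \Subset K_1 \Subset \cdots$ with no holes. We construct special Lagrangian immersions $f_j$ of class $[\alpha]$ near $K_j$, starting from $f_0 = f$, and formal differentials $T_j$ on $M$, homotopic to $T$ and equal to $df_j$ near $K_j$, such that
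\begin{equation} \label{propereq}
|f_j| > j \ \text{ on } \del K_j, \qquad |f_{j+1}| > j \ \text{ on } K_{j+1} \setminus \operatorname{int} K_j .
\end{equation}

Suppose that $f_j$ and $T_j$ are given. Each component of $K_{j+1} \setminus \operatorname{int} K_j$ meets $\del K_{j+1}$, so $K_{j+1}$ is obtained from $K_j$ without handles of index $n$. Hence there is a polyhedron $A$ of positive codimension such that $K_{j+1}$ can be compressed into any neighbourhood of $K_j \cup A$ by an isotopy fixed near $K_j$. The set $\{|z| > j\}$ is $(2n-2)$-connected, so $f_j$ extends to a smooth map on $M$ of norm greater than $j$ outside $K_j$. Apply Lemma~\ref{spinelemma} to this map and $T_j$, and pull back by the compression. We get a special Lagrangian immersion near $K_{j+1}$ satisfying the second condition in~\eqref{propereq}.

Now apply Proposition~\ref{pushprop} with $N' = K_{j+1}$, $R_0 = j$ and $R = j+1$. Precomposing with an embedding close to the identity makes the result defined near $K_{j+1}$. This is $f_{j+1}$. Since a collar does not change the homotopy type, the homotopy extension property gives $T_{j+1}$. Both $f_{j+1} - f_j$ and the homotopy from $T_j$ to $T_{j+1}$ are as small as we like on $K_j$.

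If these errors decrease fast enough, then $f_j$ converges smoothly on compact sets to a special Lagrangian immersion $F$, close to $f$ on $K$, and the homotopies concatenate to one from $T$ to $dF$. All periods of $F^* \lambda - \alpha$ vanish. By~\eqref{propereq} we have $|F| > j - 1$ outside $K_j$, so $F$ is proper.
\end{proof}

\begin{thm} \label{classthm}
A connected manifold $M$ of dimension $n \geq 2$, without boundary, admits a proper special Lagrangian immersion into $\C^n$ if and only if $M$ is noncompact, $M$ is orientable, and $TM \otimes \C$ is trivial. In that case every class in $H^1(M; \R)$ is the Liouville class of such an immersion.
\end{thm}
\begin{proof}
On a special Lagrangian the coordinate functions are harmonic, $\real \Omega$ is a volume form, and the differential complexifies to a trivialization of $TM \otimes \C$. So the conditions are necessary. Conversely, choose a metric and an orientation on $M$, and a unitary trivialization of $TM \otimes \C$. Its restriction $T$ to $TM$ has Lagrangian images, and $T^* \Omega = \upsilon \, \vol$ for a function $\upsilon : M \to S^1$. Multiplying the first component of $T$ by $\upsilon^{-1}$ gives a formal differential. Now apply Theorem~\ref{rungethm} with $K$ empty.
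\end{proof}

\section{Examples and the exceptional calibrations} \label{examplesec}

Theorem~\ref{classthm} applies to every stably parallelizable open manifold of dimension at least two, and so to every contractible one. In low dimensions the condition on $TM \otimes \C$ simplifies. An open $n$-manifold has the homotopy type of a complex of dimension at most $n-1$, and if it is orientable then $TM \otimes \C$ has structure group $\mathrm{SU}(n)$. For $n \leq 4$ this bundle is trivial, because $\mathrm{SU}(n)$ is $2$-connected. For $n = 5, 6$ we have $\pi_4(\mathrm{SU}(n)) = 0$, so the only obstruction is $c_2(TM \otimes \C) = -p_1(M) \in H^4(M; \mathbb Z)$.

Special Lagrangians of the appropriate phase in $\C^3 \subset \R^7$ are associative, and those in $\C^4 = \R^8$ are Cayley~\cite{HL}. Any calibrated submanifold of Euclidean space is orientable and noncompact. So we obtain the answer for these two calibrations as well.

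\begin{cor} \label{exceptionalcor}
A connected $3$-manifold admits a proper associative immersion into $\R^7$, and a connected $4$-manifold admits a proper Cayley immersion into $\R^8$, if and only if it is noncompact and orientable. In particular every exotic $\R^4$ is a complete, properly immersed Cayley submanifold of $\R^8$.
\end{cor}

Next we return to calibrated subbundles. Call an immersion \emph{ruled} if each point lies on a curve which is mapped onto a straight line. The twisted conormal bundles $N^* L + \mu$ of~\cite{Bo, KL}, for $L$ of positive codimension, are ruled in this sense by the lines in their affine fibres.

\begin{cor} \label{ruledcor}
For $n \geq 2$, every special Lagrangian immersion $f : M \to \C^n$ of a connected manifold is a limit, smoothly on compact sets, of proper special Lagrangian immersions of $M$ which are not ruled.
\end{cor}
\begin{proof}
The Lagrangian catenoid $\{ \zeta u : u \in S^{n-1} \subset \R^n, \ \imag((-i)^{n-1} \zeta^n) = 1 \}$ of~\cite{HL} is special Lagrangian. It contains no line segment. Indeed, its points are real $n \times 2$ matrices of rank one, so along a segment either $u$ or $\arg \zeta$ would be constant, and neither the plane curve nor a sphere contains a segment. By compactness, no immersion which approximates a small disc in the catenoid closely enough is ruled.

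Let $K \subset M$ be a smooth compact domain with no holes, and let $B$ be a small closed ball disjoint from $K$. Then $K \cup B$ has no holes. Apply Theorem~\ref{rungethm}, with $T = df$ and $\alpha = f^* \lambda$, to the immersion which equals $f$ near $K$ and which maps a neighbourhood of $B$ into the catenoid, preserving orientation.
\end{proof}

\section{Conclusion} \label{conclusionsec}

McLean's theorem~\cite{Mc} says that the deformations of a closed special Lagrangian form a finite dimensional space. Theorem~\ref{rungethm} shows that proper special Lagrangians in $\C^n$ are at the opposite extreme: on compact domains without holes they are subject only to topological constraints. Any rigidity of calibrated subbundles in this setting must therefore come from a condition at infinity. Our construction gives no control of the curvature or of the volume growth.

It also produces immersions rather than embeddings, and we do not know which manifolds admit proper special Lagrangian embeddings. For the exceptional calibrations, Corollary~\ref{exceptionalcor} settles only existence. We have not proved a Runge theorem for general associative or Cayley immersions, nor characterized the coassociative $4$-manifolds in $\R^7$. The local model for Theorem~\ref{twistthm} makes sense in all three geometries. However, our proof uses in an essential way that matching the sheets to the boundary is a scalar Dirichlet problem, and a substitute for this would be needed.

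\appendix

\section{A regularity lemma for the Poisson equation} \label{appendixsec}

We prove here the lemma used in Theorem~\ref{twistthm}, in the notation of that proof. All functions are considered near $C_1 \times D$, and $w = w_1 + i w_2$.

\begin{lemma} \label{appendixlemma}
Regard $\Sigma \times \C$ as a family either over $(b,h)$ or over $\Sigma$, and let $L$ be the Laplacian of a smooth metric on the fibres. For $\mu \in \cE^0$, the equation $La = \mu$ has a solution
\[
a = a_0(p) + a_1(p) w_1 + a_2(p) w_2 + a', \qquad a_j \in C^{\infty}(\Sigma), \quad a' \in \cE^2 .
\]
Also, for complex valued $\varrho \in \cE^1$, the equation $(\del_{\tau} + i \del_{\theta}) \xi = \varrho$ has a solution $\xi \in \cE^1$.
\end{lemma}
\begin{proof}
Cut off $\mu$ outside a neighbourhood of $C_1 \times D$, and put $a = G\mu$ as in~\eqref{Geq}. Let $Z$ denote any product of the coordinate vector fields of $(b, h, \sigma)$ and the fields $w_i \del_{w_j}$. Then $Z\mu \in \cE^0$, so $Z\mu$ lies in $L^q$ on the fibres for every finite $q$, locally uniformly in the parameters. In particular $a$ and all its parameter derivatives lie in $W^{2,q}$.

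We claim that every $Za$ lies in $W^{2,q}$. Suppose this is known for shorter products, and that $Z$ contains a field tangent to the fibres. Then $Za \in W^{1,q}$ and $LZa = Z\mu + [L,Z]a$. The last term is a sum of smooth second order operators on the fibres applied to shorter products, so it lies in $L^q$. Interior regularity proves the claim. Hence $Za \in C^{1,\gamma}$ for every $\gamma < 1$.

It follows that the coefficients $a_j$ of the first order Taylor polynomial of $a$ at $w=0$ are smooth in $p$. For the remainder $a'$, each $Za'$ lies in $C^{1,\gamma}$ and vanishes to first order at $w=0$. This is clear for derivatives in $p$. If it holds for $Za'$, then $w_i \del_{w_j} Za' = O(|w|^{1+\gamma})$, so it holds for that function too. Thus $Za' = O(|w|^{1+\gamma})$ for all $Z$ and all $\gamma < 1$, which says that $a' \in \cE^2$.

Finally, $\del_{\tau} + i \del_{\theta} = 2 \bar w \del_{\bar w}$. Use the first part to solve $4 \del_w \del_{\bar w} a = 2\varrho / \bar w \in \cE^0$, and take $\xi = \del_w a'$.
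\end{proof}

\end{document}
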